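\documentclass[10pt,reqno,a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\usepackage[colorlinks,linkcolor=blue,citecolor=red]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem*{remarks*}{Remarks}
\numberwithin{equation}{section}
\newcommand{\T}{\mathbb{T}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\pt}{\partial}
\newcommand{\ov}{\overline}
\newcommand{\eu}{\mathrm{e}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Hc}{\mathcal{H}}
\newcommand{\Sc}{\mathcal{S}}
\newcommand{\Nc}{\mathcal{N}}
\newcommand{\Lt}{\widetilde{L}}
\newcommand{\ub}{\mathbf{u}}
\newcommand{\eb}{\mathbf{e}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
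\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newcommand{\step}[1]{\medskip\noindent\textbf{Step #1.}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Smooth blow-up for CS-DNLS]{Finite-time blow-up with general smooth data for\\ the Calogero--Sutherland derivative NLS on $\T$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We describe all finite-time blow-up solutions of the focusing Calogero--Sutherland derivative NLS on the torus with smooth data in the Hardy space, without any finite-gap or size assumption. Each of them is a finite sum of bubbles of unit mass, concentrating at distinct points, plus a remainder that stays smooth up to the blow-up time $T$. For real-analytic data the rate is quantized,
$$
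\|u(t)\|_{H^s}\sim (T-t)^{-2s\nu}\quad\mbox{with an integer $\nu\geq1$}.
$$
For $C^\infty$ data this is false: we construct smooth solutions that blow up faster than any power.

A blow-up solution is determined by its limiting remainder and the final positions and velocities of its bubbles. The remainder vanishes at the concentration points, and it can be any nonzero analytic chiral function that does so. We show that every choice of positions, velocities, individual rates in $\N\cup\{\infty\}$, and total mass larger than the number of bubbles occurs. Finally, all blow-up is unstable: the data with global solutions form a dense $G_\delta$ set.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction and main results}

\subsection{Setup and background}
The subject of this paper is the \emph{focusing Calogero--Sutherland derivative NLS}
\begin{equation*}\tag{CS}\label{CS}
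\boxed{i\pt_tu=-\pt_x^2u-2D\Pi(|u|^2)u,\qquad (t,x)\in\R\times\T,}
\end{equation*}
where $\T=\R/2\pi\mathbb Z$, $D=-i\pt_x$, and $\Pi$ projects onto the Hardy space $L^2_+$ of functions with nonnegative frequencies. We write $H^s_+=H^s(\T)\cap L^2_+$, $H^\infty_+=\bigcap_sH^s_+$ and $\la f,g\ra=\frac1{2\pi}\int_\T f\bar g$. Elements of $L^2_+$ are also viewed as holomorphic functions of $z\in\D$, with $z=\eu^{ix}$ on the boundary. We call them \emph{analytic} if they extend holomorphically across $\pt\D$.

Let $Sf=zf$ be the shift, $T_gf=\Pi(gf)$, and let $L_q=D-T_qT_{\bar q}$ be the Lax operator. We use the following results of Badreddine \cite{Ba24}, in the form recorded in \cite[Proposition~2.1]{CL}. Every $u_0\in H^\infty_+$ generates a unique maximal solution $u\in C(I;H^\infty_+)$, the mass $\|u(t)\|_{L^2}^2$ is conserved, and for $t\in I$ and $z\in\D$,
\begin{equation*}\tag{EF}\label{EF}
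\boxed{u(t,z)=\big\la(1-z\eu^{-it(2L_{u_0}+1)}S^*)^{-1}u_0,1\big\ra.}
\end{equation*}
Explicit formulae of this kind go back to G\'erard \cite{Ge}.

Our starting point is the work of Chen and Lenzmann \cite{CL} on \emph{finite-gap potentials}. These are the $u_0$ for which consecutive eigenvalues of $L_{u_0}$ eventually differ by $1$. They are special rational functions \cite{Ba25}, and for them \eqref{EF} only involves matrices. Two results on blow-up were known on the torus.
\begin{itemize}
\item For finite-gap data, \cite[Theorem~1.1]{CL} gives a decomposition into bubbles at distinct points and the rate $(T-t)^{-2s\nu}$ with $\nu\in\N=\{1,2,\dots\}$. Examples are given there with $\nu=1$, bubbles on a regular polygon, and any mass in $(1,\infty)\setminus\{2\}$. The case of general data and the existence of rates $\nu\geq2$ are left open.
\item For all smooth data, G\'erard and Pushnitski \cite{GP} recently proved that the contraction in \eqref{EF} has a finite-dimensional unitary part. They deduced that mass is lost in integer units and that there is no blow-up if $\|u_0\|_{L^2}\leq1$ (the endpoint is also announced in \cite{CL}).
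\end{itemize}

\subsubsection*{The equation on the line}
On $\R$, smooth blow-up solutions were constructed in \cite{KKK} and, with higher quantized rates but without the Hardy space condition, in \cite{JK}. Soliton resolution in the $L^2$ topology is treated in \cite{KK,TZ}. Jeong, Kim, Kim and Kwon \cite{JKKK} proved that a smooth \emph{single-bubble} blow-up solution has either a quantized or a super-polynomial (`exotic') rate. They ask whether smooth exotic solutions exist, and they name the multi-bubble case as a main remaining problem. We settle the periodic versions of both questions for data in $H^\infty_+$.

\subsection{Universality of blow-up for smooth data}
The first result removes the finite-gap hypothesis from \cite[Theorem~1.1]{CL}.

\begin{theorem}[Universal blow-up dynamics]\label{thm:main}
Let $u_0\in H^\infty_+$, and suppose that the solution of \eqref{CS} blows up at time $0<T<\infty$. Then there are an integer $1\leq M<\|u_0\|_{L^2}^2$ and $C^\infty$ functions $\beta_j(t)\in\C$, $\omega_j(t)=|\omega_j(t)|\eu^{-ix_j(t)}\in\ov\D$ and $w(t)\in H^\infty_+$, defined in a neighborhood of $T$, such that
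\be\label{eq:decomp}
\boxed{u(t,z)=\sum_{j=1}^M\frac{\beta_j(t)}{1-\omega_j(t)z}+w(t,z)}
\ee
for $t<T$ close to $T$. With $\lambda_j=1-|\omega_j|^2$ and $u_*=w(T)$, the following hold.
\begin{enumerate}
\item[(i)] \textbf{Bubbles:} We have $\lambda_j(t)>0=\lambda_j(T)$ for $t<T$, and $|\beta_j|^2=(1+O(T-t))\lambda_j$. For every $s>0$,
$$
\|u(t)\|_{H^s}^2=\big(\Gamma(2s+1)+o(1)\big)\sum_{j=1}^M\lambda_j(t)^{-2s}\quad\mbox{as $t\nearrow T$}.
$$
\item[(ii)] \textbf{Remainder:} The points $x_j(T)\in\T$ are distinct, $u_*$ vanishes at each of them, and $\|u_*\|_{L^2}^2=\|u_0\|_{L^2}^2-M>0$.
\item[(iii)] \textbf{Rates:} For each $j$, either
$$
\lambda_j(t)=c_j(T-t)^{2\nu_j}+O((T-t)^{2\nu_j+1})\quad\mbox{with $c_j>0$ and $\nu_j\in\N$,}
$$
or $\lambda_j(t)=O((T-t)^k)$ for all $k$, in which case we put $\nu_j=\infty$. In all cases,
$$
\int_0^T\log\|u(t)\|_{H^s}\,dt<\infty\quad\mbox{for every $s>0$.}
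$$
\item[(iv)] \textbf{Quantization:} If $u_0$ is analytic, then all $\nu_j$ are finite. Thus $\|u(t)\|_{H^s}\sim(T-t)^{-2s\nu}$ with $\nu=\max_j\nu_j$.
\end{enumerate}
\end{theorem}

\begin{remarks*}
1) Part (iv) covers all polynomial and all rational data. By Theorem \ref{thm:rates} below, it fails for $C^\infty$ data.

2) The mass identity and the bound on $M$ are contained in \cite{GP}. Our proof yields them again.

3) Past $T$, the right side of \eqref{EF} is again a smooth solution outside a closed set of times of measure zero; see Corollary \ref{cor:null}.
\end{remarks*}

\subsection{Existence of finite-time blow-up}
A \emph{state} $X$ consists of a \emph{field} $q\in H^\infty_+$ and a finite, possibly empty, set of \emph{particles} $(x_j,v_j)\in\T\times\R$, where the $x_j$ are distinct zeros of $q$. By Theorem \ref{thm:main}, a blow-up solution has a \emph{terminal state}, with field $u_*$ and particles $(x_j(T),\dot x_j(T))$. This state and the $\nu_j$ do not depend on the choice of \eqref{eq:decomp}; see Subsection \ref{ss:proofmain}.

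\begin{theorem}[Blow-up with prescribed terminal state]\label{thm:inverse}
Let $T\in\R$, and let $X$ be a state with field $q$ and $M\geq1$ particles. Let $m_j\in\N\cup\{\infty\}$ be the order of vanishing of $q$ at $x_j$.
\begin{enumerate}
\item[(i)] \textbf{Uniqueness:} At most one maximal smooth solution blows up at time $T$ with terminal state $X$. Its rates satisfy $m_j\leq2\nu_j-1$, with equality if $m_j$ is odd or infinite.
\item[(ii)] \textbf{Existence:} Suppose that all $m_j$ are finite, set $n_j=\lfloor m_j/2\rfloor+1$, and suppose that none of the numbers
\be\label{eq:bj}
b_j=\frac{2}{(2n_j-1)(n_j-1)!}\,\pt_x^{2n_j-1}\big(\eu^{-iv_j(x-x_j)/2}q\big)\Big|_{x=x_j}
\ee
is zero. Then such a solution exists on some interval $(T-\delta,T)$, with
$$
\boxed{\nu_j=n_j\quad\mbox{and}\quad c_j=|b_j|^2.}
$$
It is analytic in $x$ if $q$ is.
\end{enumerate}
\end{theorem}

The condition $b_j\neq0$ is automatic if $m_j$ is odd, and it excludes at most one value of $v_j$ if $m_j$ is even. Hence \emph{an analytic $q$ and a finite set $\emptyset\neq Z\subset\T$ are the remainder and the concentration set of a blow-up solution if and only if $q\neq0$ and $q|_Z=0$}. The condition cannot simply be dropped: Subsection \ref{ss:example} gives a state with nonzero rational field that no solution attains.

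\begin{theorem}[All rates occur]\label{thm:rates}
Let $M\geq1$. Choose any distinct $x_1,\dots,x_M\in\T$, any $v_1,\dots,v_M\in\R$, any $\nu_1,\dots,\nu_M\in\N\cup\{\infty\}$ and any $\mathfrak M>M$. Then there is $u_0\in H^\infty_+$ of mass $\mathfrak M$ whose solution blows up in finite time with exactly these concentration points, final velocities and rates. If all $\nu_j$ are finite, $u_0$ can be taken to be a finite-gap potential.
\end{theorem}

\begin{remarks*}
1) If some $\nu_j=\infty$, then $(T-t)^k\|u(t)\|_{H^s}\to\infty$ for all $k$ and all $s>0$. So smooth exotic blow-up exists at every mass above $1$.

2) We do not determine which flat functions $\lambda_j$ occur, nor the exact regularity between analytic and $C^\infty$ at which quantization breaks down. We also have no general existence criterion when some $b_j=0$ or $m_j=\infty$.
\end{remarks*}

\subsection{Instability of blow-up}
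The examples of \cite{CL} were shown there to be limits of global solutions. This is true of every blow-up solution.

\begin{theorem}[Generic global existence]\label{thm:generic}
The set of $u_0\in H^\infty_+$ whose solution exists for all $t\in\R$ is a dense $G_\delta$ subset of $H^\infty_+$.
\end{theorem}

\subsection{Strategy of the proofs and main novelties}
From \cite{CL} we take the principle that bubbles correspond to unimodular eigenvalues of the contraction $A_t$ in \eqref{EF}, the virial identity for the eigenvectors, and the relation between $|\beta_j|^2$ and $\lambda_j$. The use of the Wold decomposition in this context comes from \cite{GL,GP}; it also serves to reconstruct defocusing potentials in \cite{Ba26}.

For general data, $\omega_j(t)$ is not an isolated eigenvalue, and $u(t,z)$ has no continuation to $|z|>1$. We conjugate $A_t$ to a smoothing perturbation of $S^*$. This gives a Fredholm determinant that is smooth on $\R\times\ov\D$ and has simple zeros. We divide by these zeros using almost analytic extensions, as in Nirenberg's proof of the preparation theorem \cite{Ni}.

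Next, we attach to every state a Lax operator, which couples $L_q$ to the Lax matrix of the Calogero--Sutherland particle system \cite{Mo}. Then \eqref{CS} extends to a flow on the set of states that is defined for all times. Blow-up solutions are obtained by flowing backwards from a state with particles. (For blow-up with prescribed remainder in another model, by other methods, see \cite{JLR}.) An exact identity expresses $\beta_j(t)$ through a free Schr\"odinger evolution. It gives the rates, and it is stable enough to let us raise the order of vanishing of $q$ infinitely many times.

Finally, since the Lax operator is bounded below, the determinant extends to $\im t<0$. This makes $\log\lambda_j$ integrable. For analytic data, $\beta_j$ is of Gevrey class $2$ in time, and a flat function of this class has a non-integrable logarithm. This is the classical quasi-analyticity mechanism in a half-plane; compare \cite{Ca}.

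\section{The explicit formula on an extended phase space}\label{sec:flow}

\subsection{The Lax operator of a state}
Fix a state $X$ with field $q$ and $N\geq0$ particles $(x_j,v_j)$, and put $\zeta_j=\eu^{ix_j}$. Let $\Hc^r=H^r_+\oplus\C^N$ with norm $\|\cdot\|_r$, and let $\Hc=\Hc^0$. We write $\eb_j$ for the standard basis of $\C^N$ and $D$ for $D\oplus0$. Set
$$
\ub=(q,1,\dots,1),\qquad\one=(1,0),\qquad\Sigma=S\oplus\diag(\zeta_j),\qquad h_j=\frac{\zeta_jq}{z-\zeta_j}\in H^\infty_+,
$$
and define
\be\label{eq:L}
\boxed{L(g,c)=\Big(L_qg+\sum_kc_kh_k,\ \big(\la g,h_j\ra+\sum_k\ell_{jk}c_k\big)_{j}\Big)}
\ee
with $\ell_{jj}=(v_j-1)/2$ and $\ell_{jk}=\zeta_k/(\zeta_j-\zeta_k)$ for $j\neq k$. The operator $V=L-D$ is bounded and symmetric. So $L$ is self-adjoint on $\Hc^1$, bounded below, and has compact resolvent. The operator $\Lt=L+\la\cdot,\ub\ra\ub$ satisfies
\be\label{eq:comm}
\Lt\one=0,\qquad\Lt\Sigma=\Sigma(L+1).
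\ee
This follows componentwise from the identities
$$
T_{\bar q}(zg)=zT_{\bar q}g+\la zg,q\ra,\qquad\zeta_j(h_j+q)=zh_j,\qquad\zeta_k(\ell_{jk}+1)=\zeta_j(\ell_{jk}+\delta_{jk}).
$$
Define
$$
A_t=\eu^{-it(2L+1)}\Sigma^*.
$$
For real $t$, the adjoint $A_t^*$ is an isometry with range $\one^\perp$, and \eqref{eq:comm} holds with $A_t^*$ in place of $\Sigma$. In particular,
\be\label{eq:defect}
\|A_tg\|_0^2=\|g\|_0^2-|\la g,\one\ra|^2.
\ee
We call $t\in\R$ \emph{singular} for $X$ if $A_t$ has an eigenvalue on $\pt\D$, and \emph{regular} otherwise.

By \eqref{eq:comm}, we have $\Sigma^*\eu^{-it\Lt^2}=\eu^{-it(L+1)^2}\Sigma^*$. This gives the basic conjugation
\be\label{eq:conj}
B_t:=\eu^{-it\Lt^2}A_t\eu^{it\Lt^2}=(1+K_t)\Sigma^*,
\ee
where
\be\label{eq:K}
K_t=\eu^{-it\Lt^2}\eu^{itL^2}-1=-i\int_0^t\eu^{-is\Lt^2}\mathsf P\eu^{isL^2}ds,\qquad
\mathsf P=\Lt^2-L^2=\la\cdot,\ub\ra\Lt\ub+\la\cdot,L\ub\ra\ub.
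\ee
We compare $B_t$ with $\Sigma_0^*=S^*\oplus0$. For $|z|\leq1$, the operator $1-z\Sigma_0^*$ is injective on $\Hc$. Let $R(z)=\sum_nz^n\Sigma_0^{*n}$, defined on $\Hc^1$, be its inverse.

\begin{lemma}\label{lem:tame}
Let $E_r=1+\|q\|_{H^r}$. For integers $r\geq0$, for $|z|\leq1$, and for any function $U$ of $L$ or of $\Lt$ with norm at most one,
\begin{align*}
\|R(z)g\|_r&\lesssim\|g\|_{r+1},&\|Vg\|_r&\lesssim\|g\|_r+E_{r+1}\|g\|_0,\\
\|Ug\|_r&\lesssim\|g\|_r+E_r\|g\|_0,&\|K_tg\|_r&\lesssim|t|E_{r+1}\|g\|_0.
\end{align*}
The constants depend only on $r$, the particles, and an upper bound for $E_2$.
\end{lemma}

\begin{proof}
The $n$-th Fourier coefficient of $R(z)g$ is bounded by $\sum_{l\geq n}|\widehat g(l)|$, so the first bound is Hardy's inequality. It gives $\|h_j\|_{H^r}\lesssim E_{r+1}$, because $h_j=\zeta_jR(\zeta_j)S^*q$. Since $T_{\bar q}$ lowers frequencies, $\|T_{\bar q}g\|_{H^r}\lesssim E_1\|g\|_{H^r}$. Young's inequality gives $\|qf\|_{H^r}\lesssim E_1\|f\|_{H^r}+E_{r+1}\|f\|_{L^2}$. The second bound follows, and it also holds for $\Lt-D$.

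The third bound follows by induction. From $DUg=ULg-VUg$ we get
$$
\|Ug\|_{r+1}\lesssim\|g\|_{r+1}+E_{r+1}\|g\|_0+E_r\|g\|_1,
$$
and by interpolation $E_r\|g\|_1\lesssim(E_{r+1}\|g\|_0)^{r/(r+1)}\|g\|_{r+1}^{1/(r+1)}$. The last bound follows from \eqref{eq:K} and $\|\Lt\ub\|_r\lesssim E_{r+1}$.
\end{proof}

\subsection{A Fredholm determinant}
Let $\Sc$ denote the class of functions of $(t,z)\in I\times\ov\D$, with values in $\C$ or $\Hc^\infty$, that are $C^\infty$ and holomorphic in $z\in\D$. Here $I$ is an open interval. The Taylor coefficients of such a function, and all their $t$-derivatives, decay faster than any power, locally uniformly in $t$.

The operator $B_t-\Sigma_0^*=K_t\Sigma^*+0\oplus\diag(\bar\zeta_j)$ maps $\Hc$ into every $\Hc^r$, smoothly in $t$. Also $\pt_z^kR=k!\Sigma_0^{*k}R^{k+1}$. Therefore
$$
F(t,z)=1-zR(z)(B_t-\Sigma_0^*)
$$
differs from the identity by a smooth function on $\R\times\ov\D$ with values in $\mathcal L(\Hc,\Hc^r)$ for every $r$, hence with values in the trace class. It satisfies
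\be\label{eq:factor}
(1-z\Sigma_0^*)F(t,z)=1-zB_t.
\ee
We put $\Delta(t,z)=\det F(t,z)\in\Sc$. This function has no zeros with $|z|<1$. Recall that $\adj F=(\det F)F^{-1}$ is an entire function of the trace class operator $F-1$; see \cite{Si}. For $g\in\Hc^\infty$ and $|z|<1$ we obtain
\be\label{eq:cramer}
\Delta(t,z)(1-zA_t)^{-1}g=\eu^{it\Lt^2}\adj F(t,z)\,R(z)\eu^{-it\Lt^2}g.
\ee
The right side belongs to $\Sc$, since $\adj F=\Delta+(1-F)\adj F$.

\begin{lemma}\label{lem:zeros}
Let $T\in\R$ and $|\xi|=1$. Then $\Delta(T,\xi)=0$ if and only if $\bar\xi$ is an eigenvalue of $A_T$. In that case $\pt_z\Delta(T,\xi)\neq0$, and the eigenspace is spanned by a unit vector $f\in\Hc^\infty$ with $\la\ub,f\ra=1$ and $A_T^*f=\xi f$. There are at most $\|\ub\|_0^2$ such $\xi$.
\end{lemma}

\begin{proof}
By \eqref{eq:factor}, $\ker F(T,\xi)=\ker(1-\xi B_T)$, and this space consists of smooth vectors. This proves the equivalence.

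Let $A_Tf=\bar\xi f$ with $\|f\|_0=1$. As $A_T$ is a contraction, $A_T^*f=\xi f$. Hence
$$
\la\Lt f,f\ra=\la\Lt A_T^*f,A_T^*f\ra=\la(L+1)f,f\ra,
$$
which says that $|\la\ub,f\ra|=1$. This is the virial identity of \cite[Lemma~4.1]{CL}. It shows that the eigenspace is one-dimensional. Eigenvectors for different $\xi$ are orthogonal, so Bessel's inequality bounds their number.

Let $f'=\eu^{-iT\Lt^2}f$. By \eqref{eq:factor}, the functional $g\mapsto\la(1-\xi\Sigma_0^*)g,f'\ra$ vanishes on the range of $F(T,\xi)$. Differentiating \eqref{eq:factor} in $z$ shows that its value at $\pt_zF(T,\xi)f'$ is $-\bar\xi\neq0$. So $F(T,\xi)$ has kernel $\C f'$, and $\pt_zF(T,\xi)f'$ is not in its range. It follows that $\pt_z\Delta=\tr(\adj F\,\pt_zF)\neq0$.
\end{proof}

\begin{proposition}[Pole expansion]\label{prop:poles}
Let $T\in\R$. Let $\xi_1,\dots,\xi_M$ be the zeros of $\Delta(T,\cdot)$, and let $f_j$ be the vectors from Lemma \ref{lem:zeros}. On a small interval $I\ni T$ there are smooth $\omega_j:I\to\ov\D$ with $\omega_j(T)=\bar\xi_j$ and a zero-free $\Delta_1\in\Sc$ such that
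\be\label{eq:Dfactor}
\Delta(t,z)=\Delta_1(t,z)\prod_{j=1}^M(1-\omega_j(t)z).
\ee
For every $g\in\Hc^\infty$ there are smooth $y_j:I\to\Hc^\infty$ and $\mathbf w\in\Sc$ with
\be\label{eq:poles}
\boxed{(1-zA_t)^{-1}g=\sum_{j=1}^M\frac{y_j(t)}{1-\omega_j(t)z}+\mathbf w(t,z).}
\ee
Moreover, $y_j(T)=\la g,f_j\ra f_j$, and with $\lambda_j=1-|\omega_j|^2$,
\be\label{eq:approx}
\|A_ty_j-\omega_jy_j\|_r\lesssim_{r,k}\lambda_j^k\quad\mbox{for all $r$ and $k$.}
\ee
\end{proposition}

\begin{proof}
\textbf{Step 1.} Every $\phi=\sum\phi_n(t)z^n\in\Sc$ has a smooth extension to $I\times\C$, for instance $\tilde\phi=\sum\phi_n(t)z^n\chi(n\log|z|)$, where $\chi$ is smooth, equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. Let $z_*(t)$ be smooth with $|z_*|\geq1$. We claim that
\be\label{eq:division}
\frac{\phi(t,z)-\tilde\phi(t,z_*(t))}{z-z_*(t)}\in\Sc.
\ee
Indeed, for $|z|<1$ the quotient equals
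$$
\int_0^1\pt\tilde\phi\,ds+\frac{\ov{z-z_*}}{z-z_*}\int_0^1\bar\pt\tilde\phi\,ds,
$$
with the integrands evaluated at $(t,z+s(z_*-z))$. Since $\bar\pt\tilde\phi$ vanishes to infinite order on $I\times\ov\D$, every derivative of the second integral is $O(|z-z_*|^k)$ for all $k$. So all derivatives of the quotient are bounded on $I'\times\D$ for compact $I'\subset I$. This proves \eqref{eq:division}.

\step2 By Lemma \ref{lem:zeros} and the implicit function theorem, $\tilde\Delta(t,\cdot)$ has a zero $z_j(t)$ near $\xi_j$ that is smooth in $t$. It cannot lie in $\D$. Put $\omega_j=1/z_j$. The $z_j$ stay apart, so \eqref{eq:division} gives \eqref{eq:Dfactor} with $\Delta_1\in\Sc$. The function $\Delta_1$ has no zero at $t=T$, and hence none for nearby $t$. Now divide \eqref{eq:cramer} by $\Delta$, expand $\prod(1-\omega_jz)^{-1}$ in partial fractions, and apply \eqref{eq:division} to each term. This gives \eqref{eq:poles}.

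\step3 In terms of Taylor coefficients, \eqref{eq:poles} reads
\be\label{eq:powers}
A_t^ng=\sum_j\omega_j^ny_j+O(n^{-k})\quad\mbox{in $\Hc^r$, for all $r$ and $k$.}
\ee
Hence $\sum_j\omega_j^n(A_ty_j-\omega_jy_j)=O(n^{-k})$. Use this for $M$ consecutive values of $n$ and invert a Vandermonde matrix. We get $|\omega_j|^n\|A_ty_j-\omega_jy_j\|_r\lesssim n^{-k}$. Taking $n=\lceil1/\lambda_j\rceil$, or $n\to\infty$ if $\lambda_j=0$, proves \eqref{eq:approx}. In particular $y_j(T)\in\C f_j$, and pairing \eqref{eq:powers} with $f_j$ identifies the coefficient.
\end{proof}

\subsection{The extended flow}

\begin{proposition}\label{prop:flow}
In the setting of Proposition \ref{prop:poles}, the map
$$
Jg=\Big(\big\la(1-zA_T)^{-1}g,\one\big\ra,\ (\la g,f_j\ra)_j\Big)
$$
is unitary from $\Hc$ onto $L^2_+\oplus\C^M$. It carries $(L,A_T^*,\ub,\one)$ to the objects $(L,\Sigma,\ub,\one)$ of a state $\Phi_T(X)$. The field of this state is $\la(1-zA_T)^{-1}\ub,\one\ra$, and its particles are $(\arg\xi_j,\,2\la Lf_j,f_j\ra+1)$. Furthermore:
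\begin{enumerate}
\item[(i)] $\Phi_s\Phi_t=\Phi_{s+t}$. The mass of the field plus the number of particles is conserved, and so is the spectrum of $L$.
\item[(ii)] The regular times form an open set, on which the field of $\Phi_t(X)$ is a smooth solution of \eqref{CS}. If $X=u_0$ has no particles, the maximal interval of existence is the component of this set that contains $0$.
\item[(iii)] If $X$ has particles and zero field, then all times are singular.
\end{enumerate}
\end{proposition}

\begin{proof}
We have $f_j\perp\one$, because $f_j$ lies in the range of $A_T^*$. So by \eqref{eq:poles}, the first component of $Jg$ is in $H^\infty_+$ for $g\in\Hc^\infty$. Iterating \eqref{eq:defect} gives
$$
\|g\|_0^2=\sum_{n\geq0}|\la A_T^ng,\one\ra|^2+\lim_{n\to\infty}\|A_T^ng\|_0^2,
$$
and by \eqref{eq:powers} the limit is $\sum_j|\la g,f_j\ra|^2$. Thus $J$ is isometric. It sends $A_T^{*n}\one$ to $(z^n,0)$ and $f_j$ to $\eb_j$. Hence it is unitary, $JA_T^*J^{-1}=S\oplus\diag(\xi_j)$, and $J\ub=(q',1,\dots,1)$ with $q'\in H^\infty_+$.

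The operator $L'=JLJ^{-1}$ satisfies \eqref{eq:comm} with these new objects. Apply this relation to $\eb_k$. The first component $h\in H^\infty_+$ of $L'\eb_k$ then obeys $(z-\xi_k)h=\xi_kq'$, so $q'(\xi_k)=0$. Likewise $\la L'\eb_k,\eb_j\ra=\xi_k/(\xi_j-\xi_k)$ for $j\neq k$. Therefore $\Phi_T(X)$ is a state, and its Lax operator agrees with $L'$ on the $\eb_k$. Both operators satisfy \eqref{eq:comm}, so by induction they also agree on all $(z^n,0)$. These vectors span a core for the operator \eqref{eq:L}, and both operators are self-adjoint. Hence they are equal.

The state $\Phi_T(X)$ depends only on the unitary equivalence class of $(L,A_T^*,\ub,\one)$, and $A_{t+s}=\eu^{-is(2L+1)}A_t$. This gives (i). Regular times form an open set by Lemma \ref{lem:zeros}. If $t_0$ is regular, then by (i) and \eqref{EF} the field of $\Phi_t(X)$ coincides, for $t$ near $t_0$, with the solution whose value at $t_0$ is $\Phi_{t_0}(X)$. Conversely, conservation of mass and (i) show that all times in the interval of existence are regular. This proves (ii). If $q=0$, then $\C^N$ reduces $L$ and $\Sigma$, and $A_t$ is unitary on it. This proves (iii).
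\end{proof}

\section{Universal blow-up dynamics for smooth data}\label{sec:main}

Let $X$ be a state and $T$ a singular time. We apply Proposition \ref{prop:poles} with $g=\ub$, so that $y_j(T)=f_j$, and we put
$$
\beta_j=\la y_j,\one\ra,\qquad w=\la\mathbf w,\one\ra,\qquad\omega_j=|\omega_j|\eu^{-ix_j(t)}.
$$
Then the field $u(t)$ of $\Phi_t(X)$ is given by \eqref{eq:decomp}. By \eqref{eq:Dfactor}, a time $t$ near $T$ is singular exactly when some $\lambda_j(t)=0$. From \eqref{eq:defect} and \eqref{eq:approx} we get
\be\label{eq:beta}
|\beta_j|^2=\lambda_j\|y_j\|_0^2+O(\lambda_j^2)=(1+O(|t-T|))\lambda_j.
\ee
In particular $\lambda_j=O((t-T)^2)$. So we may differentiate $A_ty_j-\omega_jy_j=O((t-T)^2)$ at $t=T$ and pair with $f_j$. The result is
\be\label{eq:velocity}
\dot x_j(T)=2\la Lf_j,f_j\ra+1.
\ee

\subsection{Complex times}

\begin{proposition}\label{prop:log}
For each $j$, either $\lambda_j$ vanishes identically near $T$, or $\log\lambda_j$ is integrable near $T$.
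\end{proposition}

\begin{proof}
Write $t=\sigma-i\eta$. For $\eta>0$, the operator $A_t$ is trace class and holomorphic in $t$. The functions
$$
\tau(t,z)=\det(1-zA_t),\qquad\Nc(t,z)=\la\adj(1-zA_t)\ub,\one\ra
$$
are entire in $z$. Let $\tau_n(t)$ and $\Nc_n(t)$ be their Taylor coefficients.

\step1 We identify the boundary values. For $\eta>0$ we have $A_t\Lt^k=(L+1)^kA_t$. Multiply by $A_t^{n-1}$ and take traces, for $k=1$ and $k=2$. This gives
\be\label{eq:traces}
\tr A_t^n=\la A_t^n\ub,\ub\ra=:\mu_n(t),\qquad\dot\mu_n=-in\tr((2L+1)A_t^n)=-in\tr(A_t^n\mathsf P).
\ee
Since $\log\tau=-\sum_{n\geq1}\mu_nz^n/n$, the coefficients $\tau_n$ and $\Nc_n$ are polynomials in the $\mu_l$ and the $\la A_t^l\ub,\one\ra$. By Lemma \ref{lem:tame}, each of them is smooth with bounded derivatives on the closed strip $0\leq\eta\leq2$. The identity $\dot\mu_n=-in\tr(A_t^n\mathsf P)$ persists at $\eta=0$, as $\mathsf P$ has finite rank.

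For real $t$ we have $\dot B_t=-i\eu^{-it\Lt^2}\mathsf PA_t\eu^{it\Lt^2}$. So for $|z|<1$,
$$
\pt_t\log\Delta=-z\tr\big((1-zB_t)^{-1}\dot B_t\big)=i\sum_{n\geq1}z^n\tr(A_t^n\mathsf P)=\pt_t\log\tau.
$$
At $t=0$ we have $\Delta=\prod(1-\bar\zeta_jz)$ and $\mu_n=\widehat{|q|^2}(n)+\sum\bar\zeta_j^n$. Hence for all real $t$,
\be\label{eq:tauDelta}
\tau=\Delta\exp\Big(-\sum_{n\geq1}\widehat{|q|^2}(n)\frac{z^n}n\Big),\qquad\Nc=\tau u.
\ee
The exponential is smooth and zero-free on $\ov\D$. Thus $\tau,\Nc\in\Sc$.

\step2 For real $t$, the operator $F-1$ and its derivatives are $O(1+|t|)$ in trace norm. So each derivative of $\tau$ and $\Nc$ is $O(\eu^{C|t|})$ on $\R\times\ov\D$, and
$$
|\eu^{-t^2}\pt_t^k\tau_n(t)|\lesssim_{k,l}(1+n)^{-l}\quad\mbox{for $\eta=0$.}
$$
For $\eta=1$, Cauchy's estimates give the bound $C_{k,a}\eu^{-an}$ for every $a>0$, because $\|A_t\|_{\rm tr}$ is bounded for $\frac12\leq\eta\leq\frac32$. By the three lines theorem,
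$$
|\eu^{-t^2}\pt_t^k\tau_n(t)|\lesssim_{k,l,a}(1+n)^{-l}\eu^{-an\eta}\quad\mbox{for $0\leq\eta\leq\tfrac12$.}
$$
The same holds for $\Nc_n$. Therefore, for every $a>0$, the functions $\tau$, $\Nc$ and their derivatives are continuous on the closed region
\be\label{eq:region}
0\leq\eta\leq\tfrac12,\qquad|z|\leq\eu^{a\eta}.
\ee

\step3 Fix $j$, and write $\lambda=\lambda_j(\sigma)$ and $\xi=\eu^{ix_j(\sigma)}$ for $\sigma$ near $T$. By \eqref{eq:Dfactor}, \eqref{eq:decomp}, \eqref{eq:beta} and \eqref{eq:tauDelta},
$$
|\tau(\sigma,\xi)|\lesssim\lambda,\qquad|\Nc(\sigma,\xi)|\sim\lambda^{1/2}.
$$
Consider the domain
$$
\Omega=\{\sigma-i\eta:\ |\sigma-T|<\delta,\ \lambda_j(\sigma)<\eta<\delta\}
$$
with $\delta$ small. On $\ov\Omega$ we have $|\tau(t,\xi)|\leq C_0\eta$. Put $d=\pt_z\tau(T,\xi_j)\neq0$ and $a=4C_0/|d|$. The disc $|z-\xi|\leq a\eta$ lies in \eqref{eq:region}, and $|\pt_z\tau-d|\leq|d|/4$ on it if $\delta$ is small. So $|\tau(t,z)-d(z-\xi)|\leq|d|a\eta/2$ there. By Rouch\'e's theorem, $\tau(t,\cdot)$ has exactly one zero $Z(t)$ in this disc, and $Z$ is holomorphic in $\Omega$.

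The function $b(t)=\Nc(t,Z(t))=\Nc(\sigma,\xi)+O(\eta)$ is bounded and holomorphic in $\Omega$. It is continuous up to the smooth boundary arc $\eta=\lambda_j(\sigma)$, and $|b|\sim\lambda_j(\sigma)^{1/2}$ on that arc. If $b\equiv0$, then $\lambda_j\equiv0$. Otherwise $\log|b|$ is integrable with respect to harmonic measure. On compact subarcs of a smooth boundary arc, harmonic measure is comparable to length \cite[Chapter~II]{GM}. The claim follows.
\end{proof}

\begin{corollary}\label{cor:null}
For $u_0\in H^\infty_+$, the singular times form a closed set of measure zero.
\end{corollary}

\begin{proof}
Consider the set of $T$ such that every neighborhood of $T$ meets the singular times in positive measure. This set is closed. It is open by Proposition \ref{prop:log}, and it does not contain $0$. Hence it is empty.
\end{proof}

\subsection{Analytic data}

\begin{proposition}\label{prop:analytic}
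Suppose that the field of $X$ is analytic. Then $u(t)$ is analytic at all regular times. Moreover, one can choose the functions in Proposition \ref{prop:poles} so that each $\lambda_j$ either vanishes identically near $T$ or has a zero of finite order at $T$.
\end{proposition}

\begin{proof}
\textbf{Step 1.} Let $q$ be holomorphic near $|z|\leq\eu^{2a}$, and let $\Hc_b=\eu^{-bD}\Hc$ with its natural norm. For $0\leq b\leq2a$, the operator $V_b=\eu^{bD}V\eu^{-bD}$ is bounded and norm-continuous in $b$. Let $Z_b$ be the invertible solution of $\pt_bZ_b=-V_bZ_b$ with $Z_0=1$. Then $\eu^{-bD}Z_b$ solves the same initial value problem as $\eu^{-bL}$, so the two are equal. Thus $\Hc_b$ is the domain of $\eu^{bL}$, with equivalent norms. The same holds for $\Lt$.

Say that a Banach space valued function of $t$ is in $G^2$ if, locally, its $k$-th derivative is bounded by $C^{k+1}k!^2$. This Gevrey class is stable under products, integration, and composition with holomorphic maps. By the spectral theorem, $\eu^{\pm itL^2}g$ and $\eu^{\pm it\Lt^2}g$ are in $G^2$ with values in $\Hc_a$ whenever $g\in\Hc_{2a}$. This applies to $g=\ub$, $L\ub$ and $\Lt\ub$. By \eqref{eq:K}, the map $t\mapsto K_t\in\mathcal L(\Hc,\Hc_a)$ is in $G^2$.

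\step2 The norm of $\Sigma_0^*$ on $\Hc_a$ is $\eu^{-a}$. So $R(z)$ is a holomorphic family of bounded operators on $\Hc_a$ for $|z|<\eu^a$. Hence $\Delta$ and the right side of \eqref{eq:cramer}, for $g=\ub$, extend holomorphically to $|z|<\eu^a$. The first claim follows. Using $\eu^{-it\Lt^2}\one=\one$, we also see that $\Delta$ and $\Delta u$ are in $G^2$, locally uniformly in $z$.

We use these holomorphic extensions in Proposition \ref{prop:poles}. Then $1/\omega_j$ is the actual pole of $u(t,\cdot)$ near $\xi_j$, and
$$
\frac{\beta_j(t)}{\omega_j(t)}=-\frac1{2\pi i}\oint_{|z-\xi_j|=\rho}u(t,z)\,dz\ \in G^2
$$
for a small fixed $\rho$. If $\lambda_j$ vanishes to infinite order at $T$, then so does $\beta_j$. Taylor's formula gives $|\beta_j(t)|\leq C^{k+1}k!|t-T|^k$ for all $k$, and hence $|\beta_j(t)|\leq C\eu^{-c/|t-T|}$. So $\log\lambda_j$ is not integrable near $T$, and $\lambda_j\equiv0$ by Proposition \ref{prop:log}.
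\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}\label{ss:proofmain}
Take $X=u_0$. By Proposition \ref{prop:flow}, $T$ is the first positive singular time. So $M\geq1$, the decomposition \eqref{eq:decomp} holds, and $\lambda_j(t)>0$ for $t<T$. By \eqref{eq:beta}, the squared $H^s$-norm of the $j$-th bubble is
$$
|\beta_j|^2\sum_n(1+n^2)^s(1-\lambda_j)^n=(\Gamma(2s+1)+o(1))\lambda_j^{-2s}.
$$
The $H^s$ inner product of a bubble with $w$ is bounded. So is that of two different bubbles, by repeated summation by parts, since $\omega_j\bar\omega_k$ stays away from $1$. This proves (i).

Since $\beta_j(T)=0$, the function $u_*$ is the field of $\Phi_T(u_0)$. Thus (ii) and the bound $M<\|u_0\|_{L^2}^2$ follow from Proposition \ref{prop:flow}. In view of \eqref{eq:velocity},
\be\label{eq:terminal}
\boxed{\mbox{the terminal state of $u$ is $\Phi_T(u_0)$.}}
\ee
Let $\nu_j$ be the order of vanishing of the smooth function $\beta_j$ at $T$. Then (iii) follows from \eqref{eq:beta}, (i) and Proposition \ref{prop:log}. Part (iv) follows from Proposition \ref{prop:analytic}.

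Finally, consider a second decomposition with properties (i) and (ii), and with parameters $\omega_j'$. The remainder $u_*$ is the weak limit of $u(t)$, and bubbles at distinct points are asymptotically orthogonal. So after relabeling, corresponding bubbles differ by $o(1)$ in $L^2$. The normalized inner product of two bubbles has squared modulus $\lambda_j\lambda_j'/(\lambda_j\lambda_j'+|\omega_j-\omega_j'|^2)$. It follows that $\omega_j-\omega_j'=o(\lambda_j)=o((T-t)^2)$. Hence the terminal state, the $\nu_j$ and the $c_j$ are the same. \qed

\section{Blow-up with prescribed terminal state}\label{sec:inverse}

\subsection{An identity for the amplitude of a bubble}

\begin{lemma}\label{lem:identity}
Let $t,x\in\R$, $\xi=\eu^{ix}$ and $y\in\Hc^\infty$. Let $G(s)\in H^\infty_+$ be the first component of $V\eu^{is(2L+1)}y$. Then
\be\label{eq:identity}
\boxed{\la y,\one\ra=-2i\int_0^t\eu^{-is}\big(\eu^{-itD^2}G(s)\big)(x-2s)\,ds+O(\|y-\xi A_ty\|_1).}
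\ee
If $q$ vanishes to order at least $m$ at $x_j$, then $G(s)$ vanishes there to order at least $m-1$.
\end{lemma}

\begin{proof}
Let $(g(s),c(s))=\eu^{is(2L+1)}y$. Then $G=\sum c_kh_k-qT_{\bar q}g$, which proves the last claim. By Duhamel's formula,
$$
g(t)=\eu^{it(2D+1)}\Big(g(0)+2i\int_0^t\eu^{-is(2D+1)}G(s)\,ds\Big).
$$
The first component of $A_t^*(y-\xi A_ty)$ is $zg(t)-\xi g(0)+\xi\la y,\one\ra$. Apply to it the functional $\Lambda\phi=(\eu^{-itD^2}\phi)(x)$, which is bounded on $H^1_+$. We have $\Lambda1=1$, and $\Lambda(z\eu^{it(2D+1)}\phi)=\xi\Lambda\phi$, as one checks on monomials. So the terms containing $g(0)$ cancel, and \eqref{eq:identity} remains.
\end{proof}

To evaluate the integral, let $\kappa>0$, $r>2\kappa+\frac12$ and $|\gamma|\lesssim|t|\leq1$. For real $\theta$ we have $|\eu^{i\theta}-\sum_{l<\kappa}(i\theta)^l/l!|\leq2|\theta|^\kappa$. Expanding in Fourier series, we obtain
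\be\label{eq:taylor}
\Big|(\eu^{-itD^2}\phi)(x+\gamma)-\sum_{l<\kappa}\frac{(it\pt_x^2+\gamma\pt_x)^l}{l!}\phi(x)\Big|\lesssim|t|^\kappa\|\phi\|_{H^r}.
\ee
The sum is zero if $\phi$ vanishes at $x$ to order at least $2\lceil\kappa\rceil-1$.

\subsection{Proof of Theorem \ref{thm:inverse}}
We may assume $T=0$. We use the notation of Section \ref{sec:main} for the given state $X$, so that $f_j=\eb_j$.

\step1 Let $n\geq1$ satisfy $2n-2\leq m_j$, and write
$$
q(x_j+y)=\alpha y^{2n-2}+\alpha'y^{2n-1}+O(y^{2n}),
$$
where $\alpha=0$ if $n=1$. We claim that
\be\label{eq:rate}
\beta_j(t)=-2i^{n-1}\frac{(2n-2)!}{(n-1)!}\Big(\alpha'-\frac{iv_j}2\alpha\Big)t^n+O(t^{n+1}).
\ee
Apply \eqref{eq:identity} to the vector $y_j(t)$ and the point $x_j(t)$. By \eqref{eq:approx} and \eqref{eq:beta}, the error term is $O(|\beta_j|^2)$. Since $y_j(t)=\eb_j+O(t)$, we have $G(s)-h_j=O(t)$ in every $H^r$. This difference vanishes at $x_j$ to order at least $2n-3$, so it contributes $O(t^{n+1})$ by \eqref{eq:taylor}. (For $n=1$ the trivial bound suffices.)

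For $h_j$ itself we use \eqref{eq:taylor} with $\kappa=n$ and $\gamma=v_jt-2s+O(t^2)$. Only $l=n-1$ contributes, and the mean of $\gamma$ over $s$ is $(v_j-1)t+O(t^2)$. Therefore
$$
\beta_j=-\frac{2(it)^n}{(n-1)!}\Big[h_j^{(2n-2)}-i(n-1)(v_j-1)h_j^{(2n-3)}\Big](x_j)+O(|t|^{n+1}+|\beta_j|^2).
$$
The term $O(|\beta_j|^2)$ can be absorbed. Moreover,
$$
h_j(x_j+y)=\frac{q(x_j+y)}{\eu^{iy}-1}=-i\alpha y^{2n-3}-\Big(i\alpha'+\frac\alpha2\Big)y^{2n-2}+O(y^{2n-1}).
$$
So the bracket equals $-i(2n-2)!(\alpha'-iv_j\alpha/2)$, which proves \eqref{eq:rate}.

\step2 By \eqref{eq:terminal} and the group law, a solution with terminal state $X$ equals $\Phi_t(X)$. So it is unique. If $m_j=\infty$, then \eqref{eq:rate} shows that $\nu_j=\infty$. If $m_j<\infty$, we take $n=n_j$ and obtain
$$
\beta_j(t)=-i^{n_j-1}b_jt^{n_j}+O(t^{n_j+1}).
$$
Thus $\nu_j\geq n_j$, with equality exactly when $b_j\neq0$. This proves (i).

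If all $b_j\neq0$, then all small $t\neq0$ are regular. So $\Phi_t(X)$ is a solution on some interval $(-\delta,0)$, and it has the stated asymptotics. Its analyticity follows from Proposition \ref{prop:analytic}. \qed

\subsection{A state that is not attained}\label{ss:example}
Let
$$
Q=1+\tfrac25z-\tfrac1{35}z^2,\qquad c=\sqrt{3/70},\qquad q=\frac{c(1-z)^2}Q,
$$
and take one particle $(x_1,v_1)=(0,\frac32)$. Here $h_1=c(z-1)/Q$, $T_{\bar q}=q(S^*)$ and $\la g,h_1\ra=-(T_{\bar q}g)|_{z=1}$. One computes
$$
cT_{\bar q}\frac1Q=\frac{25-z}{240\,Q},\qquad cT_{\bar q}\frac zQ=\frac{11z-35}{240\,Q}.
$$
Inserting this in \eqref{eq:L} shows that
$$
\phi_-=\Big(\frac{48}Q,\frac7c\Big),\qquad\phi_0=\Big(\frac{24(1+z)}Q,-\frac5c\Big),\qquad\phi_+=\Sigma\phi_-
$$
are eigenvectors of $L$ with eigenvalues $-\frac14$, $\frac14$ and $\frac34$. The vector $\phi_-+\phi_+-2\phi_0=(0,24/c)$ is fixed by $\Sigma$, so $\Sigma(\phi_+-2\phi_0)=\phi_--2\phi_0$. Consequently,
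$$
A_t^*\big(\phi_-+\eu^{-it}\phi_+-2\phi_0\big)=\eu^{3it/2}\big(\phi_-+\eu^{-it}\phi_+-2\phi_0\big).
$$
Every time is therefore singular. By \eqref{eq:terminal}, no solution has this terminal state.

\section{Existence of all blow-up rates}\label{sec:rates}

\subsection{Finite-gap potentials with prescribed rates}
We say that $q$ has \emph{type $d$} if $q=P/Q$, where $P$ and $Q$ are polynomials of degree at most $d$, $Q(0)=1$, $Q$ has no zeros in $\ov\D$, and
\be\label{eq:type}
|q|^2=\mu-2\re\frac{zQ'}Q\quad\mbox{on $\T$}
\ee
for some $\mu\in\R$. In that case
\be\label{eq:Qq}
\mu=\|q\|_{L^2}^2,\qquad Q=Q_q:=\exp\Big(-\sum_{n\geq1}\widehat{|q|^2}(n)\frac{z^n}n\Big).
\ee
Conversely, given such a $Q$ and a $\mu$ for which the right side of \eqref{eq:type} is nonnegative, the Fej\'er--Riesz theorem provides $P$. Condition \eqref{eq:type} is a reformulation of the constraints in \cite{Ba25}.

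\begin{lemma}\label{lem:type}
Let $X$ have $N$ particles and a field of type $d$. If $\Phi_t(X)$ has $M$ particles, then its field has type $d+N-M$. If $M=0$, this field is a finite-gap potential.
\end{lemma}

\begin{proof}
On $\T$, the function $\psi=z^d\bar Q/Q$ is a Blaschke product of degree $d$. By \eqref{eq:type}, it satisfies $D\psi=(|q|^2+d-\mu)\psi$. Moreover $\bar q\psi\in L^2_+$ and $\bar h_j\psi\in zL^2_+$. So the vectors $\psi_n=(z^n\psi,0)$ satisfy $L\psi_n=(n+d-\mu)\psi_n$, and $\psi_n\perp\ub$ for $n\geq1$. They are orthonormal, and their span has codimension $d+N$. Thus the eigenvalues of $L$ eventually have spacing $1$, which gives the last claim.

Each $A_t^*\psi_n$ is a unimodular multiple of $\psi_{n+1}$. With $J$ from Proposition \ref{prop:flow}, the vectors $(S\oplus\diag(\xi_j))^nJ\psi_0$ are therefore orthonormal. They tend weakly to zero, so $J\psi_0=(\psi',0)$. Then $\psi'$ is inner, and $\psi'L^2_+$ has codimension $d'=d+N-M$. Hence $\psi'$ is a Blaschke product, equal to $z^{d'}\bar Q_1/Q_1$ up to a constant.

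The new field $q'$ is orthogonal to $z\psi'L^2_+$. This means that $q'=P_1/Q_1$ with $\deg P_1\leq d'$. Finally, $L_{q'}\psi'=D\psi'-|q'|^2\psi'$ is a multiple of $\psi'$, which is \eqref{eq:type}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rates} for finite rates]
Let $\mu=\mathfrak M-M$, and let $p$ be a multiple of $\prod_j(z-\zeta_j)^{2\nu_j-1}$ of mass $\mu$. The function $Q_p$ is entire and zero-free, and $|p|^2=\mu-2\re(zQ_p'/Q_p)$ on $\T$. Write
$$
Q_p=H+E\,z\prod_j(z-\zeta_j)^{4\nu_j}
$$
with a polynomial $H$ and an entire function $E$. Define $Q_n$ by replacing $E$ with its $n$-th Taylor polynomial. Then
$$
\mu-2\re\frac{zQ_n'}{Q_n}=|p|^2+o(1)\prod_j|z-\zeta_j|^{4\nu_j-1}=(1+o(1))|p|^2
$$
uniformly on $\T$. For large $n$, we obtain a field of finite type and mass $\mu$ that vanishes at $x_j$ to order exactly $2\nu_j-1$. Theorem \ref{thm:inverse}, Lemma \ref{lem:type} and a time translation finish the proof.
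\end{proof}

\subsection{Uniform estimates at singular times}
For $\nu_j=\infty$ we shall use a field that is flat at $x_j$. The difficulty is to prevent singular times from accumulating at $0$.

\begin{lemma}\label{lem:uniform}
Fix the particles, and let constants depend on the same quantities as in Lemma \ref{lem:tame}.
\begin{enumerate}
\item[(i)] For a compact interval $I$, the set of fields with no singular time in $I$ is open in the $H^3$ topology.
\item[(ii)] Let $t$ be singular with $|t|$ small, and let $\eu^{ix}A_ty=y\neq0$. Then $|x-x_j|\lesssim|t|$ for some $j$, and after rescaling $y$, the function $G$ of Lemma \ref{lem:identity} satisfies
$$
\|G(s)-h_j\|_{H^r}\lesssim|t|E_{r+2}\quad\mbox{for $|s|\leq|t|$ and integers $r\geq0$.}
$$
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\xi A_ty=y$ with $|\xi|=1$ and $\|y\|_0=1$, and put $y'=\eu^{-it\Lt^2}y=(g,c)$. By \eqref{eq:conj}, $(1-\xi\Sigma^*)y'=\xi K_t\Sigma^*y'$. Lemma \ref{lem:tame} gives
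\be\label{eq:eigbound}
\|g\|_{H^r}\lesssim|t|E_{r+2},\qquad|\xi-\zeta_k||c_k|\lesssim|t|.
\ee

Suppose that $q_n\to q$ in $H^3$ and that $t_n\in I$ is singular for $q_n$. By \eqref{eq:eigbound} and Lemma \ref{lem:tame}, the unit eigenvectors are bounded in $\Hc^1$. So along a subsequence they converge in $\Hc$, and the times and eigenvalues converge too. Since $V_n\to V$ in norm, the limiting time is singular for $q$. This proves (i).

For small $|t|$, \eqref{eq:eigbound} forces $|\xi-\zeta_j|\lesssim|t|$ and $|c_j|\geq\frac12$ for one $j$, and $|c_k|\lesssim|t|$ for $k\neq j$. Rescale so that $c_j=1$. Then $\|y'-\eb_j\|_r\lesssim|t|E_{r+2}$. Lemma \ref{lem:tame} also gives $\|\Lt^2\eb_j\|_r+\|L\eb_j\|_r\lesssim E_{r+2}$, and hence
$$
\|\eu^{is(2L+1)}\eu^{it\Lt^2}y'-\eb_j\|_r\lesssim|t|E_{r+2}.
$$
Applying $V$ proves (ii).
\end{proof}

We shall raise the order of a zero by multiplying with
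$$
\chi_\eps(z)=\Big(\frac{1-z}{1+\eps-z}\Big)^2.
$$
The next lemma says that, for the free evolution, the resulting transition from $t^k$ to $t^{k+1}$ creates no zeros.

\begin{lemma}\label{lem:transition}
There is $k_0$ with the following property. For $k\geq k_0$ and $\varphi_\eps=(1-z)^{2k}\chi_\eps$,
$$
\big|(\eu^{-itD^2}\varphi_\eps)|_{x=0}\big|\gtrsim_k|t|^k\min(1,|t|/\eps^2)
$$
whenever $\eps>0$ and $|t|$ are small enough, depending on $k$.
\end{lemma}

\begin{proof}
\textbf{Step 1.} Let $\mathsf e_k(\theta)=\eu^{-i\theta}-\sum_{l\leq k}(-i\theta)^l/l!$. Since $\varphi_\eps$ vanishes to order $2k+2$ at $x=0$, the quantity to be estimated is $\Xi=\sum_n\widehat\varphi_\eps(n)\mathsf e_k(tn^2)$. We have $\varphi_\eps=\eps^{2k}f((1-z)/\eps)$, where
$$
f(w)=\frac{w^{2k+2}}{(1+w)^2}=\frac1{(1+w)^2}-\frac{2k+2}{1+w}+\mbox{a polynomial of degree $2k$}.
$$
The polynomial contributes $O(|t|^{k+1})$ to $\Xi$. The other two terms have Fourier coefficients
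$$
\eps^{2k+1}\big(\Psi(\eps n)+O(\eps\eu^{-\eps n/2})\big),\qquad\Psi(\xi)=(\xi-2k-2)\eu^{-\xi}.
$$
Put $\theta=t/\eps^2$ and $\varpi=|\theta|^k\min(1,|\theta|)$. Both $\mathsf e_k(\theta\xi^2)$ and its $\xi$-derivative are $O(\varpi(1+\xi)^{2k+2})$, uniformly in $\theta$. Comparing the Riemann sum with the integral, we get
\be\label{eq:Xi}
\Xi=\eps^{2k}\big(\Theta(\theta)+O((\eps+|t|)\varpi)\big),\qquad\Theta(\theta)=\int_0^\infty\Psi(\xi)\mathsf e_k(\theta\xi^2)\,d\xi.
\ee

\step2 Because $f(w)=O(w^{2k+2})$, we have
$$
f(-iy)=\int_0^\infty\Psi(\xi)\Big(\eu^{i\xi y}-\sum_{l\leq2k+1}\frac{(i\xi y)^l}{l!}\Big)d\xi.
$$
The even part of $f(-iy)$ is $(-1)^{k+1}y^{2k}\mathfrak m(y^2)$, where $\mathfrak m(Y)=Y(1-Y)/(1+Y)^2$. For $i\theta>0$, average in $y$ against the centered Gaussian of variance $2i\theta$. This gives
$$
\Theta(\theta)=\frac{(-1)^{k+1}(4i\theta)^k}{\sqrt\pi}\int_0^\infty\rho^{k-1/2}\eu^{-\rho}\,\mathfrak m(4i\theta\rho)\,d\rho.
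$$
Both sides are holomorphic for $\im\theta<0$ and continuous up to the real axis. So the formula holds for real $\theta$.

On the imaginary axis, $|\mathfrak m(Y)|\sim\min(1,|Y|)$ and $|Y\mathfrak m'/\mathfrak m|\leq4$. Hence
$$
\Big|\frac{\mathfrak m(4i\theta\rho)}{\mathfrak m(4i\theta k)}-1\Big|\leq\max\Big(\frac\rho k,\frac k\rho\Big)^4-1.
$$
Under the probability measure $\rho^{k-1/2}\eu^{-\rho}d\rho/\Gamma(k+\frac12)$, every fixed positive or negative moment of $\rho/k$ tends to $1$ as $k\to\infty$. So the mean of the right side is at most $\frac12$ for $k\geq k_0$. Thus $|\Theta(\theta)|\gtrsim_k\varpi$ for all real $\theta$, and \eqref{eq:Xi} proves the lemma.
\end{proof}

\subsection{Proof of Theorem \ref{thm:rates} (exotic case)}
Let $\mathcal J=\{j:\nu_j=\infty\}\neq\emptyset$, and fix the particles $(x_j,v_j)$. We only consider integers $k\geq k_0$ that exceed $2$ and all finite $\nu_j$. Let $\mathcal Q_k$ be the set of fields of mass $\mathfrak M-M$ whose order of vanishing at $x_j$ is exactly $2k+1$ for $j\in\mathcal J$, and exactly $2\nu_j-1$ for $j\notin\mathcal J$.

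\step1 For $q\in\mathcal Q_k$, define
$$
q_\eps=\rho_\eps\,q\prod_{j\in\mathcal J}\chi_\eps(\bar\zeta_jz)\in\mathcal Q_{k+1},
$$
where the constant $\rho_\eps\to1$ restores the mass. We have $|\pt_x^l(\chi_\eps-1)|\lesssim\eps(\eps+|x|)^{-1-l}$ for $|x|\leq\pi$. So if $\phi$ is smooth and vanishes to order $2k+1$ at $x=0$, then
\be\label{eq:pointwise}
|\pt_x^r(\chi_\eps\phi-\phi)|\lesssim\eps(\eps+|x|)^{2k-r}.
\ee
Applying this near each $x_j$ with $j\in\mathcal J$, we find
\be\label{eq:qeps}
q_\eps\to q\ \mbox{ in $H^{2k+1}$},\qquad\|q_\eps\|_{H^{2k+3}}\lesssim\eps^{-3/2}.
\ee

\step2 We claim: \emph{if $q$ has no singular time in $[-\delta,0)$, then neither has $q_\eps$ for small $\eps$.} Suppose instead that $t=t_\eps\in[-\delta,0)$ is singular for $q_\eps$ along a sequence $\eps\to0$. Then $t\to0$ by Lemma \ref{lem:uniform}(i). Take $x$, $y$ and $j$ from Lemma \ref{lem:uniform}(ii); we may assume that $j$ is fixed. Let $h=\zeta_jq_\eps/(z-\zeta_j)$. Since $y\perp\one$, the identity \eqref{eq:identity} becomes
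\be\label{eq:zero}
\frac1t\int_0^t\eu^{-is}\big(\eu^{-itD^2}G(s)\big)(x-2s)\,ds=0,\qquad x-2s=x_j+O(t).
\ee

First let $j\notin\mathcal J$ and $\nu=\nu_j$. The fields $q_\eps$ converge in $H^{2\nu+2}$. So \eqref{eq:taylor} and Lemma \ref{lem:uniform}(ii) show that the left side of \eqref{eq:zero} equals
$$
\frac{(it)^{\nu-1}}{(\nu-1)!}h^{(2\nu-2)}(x_j)+O(t^\nu)
$$
uniformly in $\eps$. This is impossible, since $h^{(2\nu-2)}(x_j)$ has a nonzero limit.

Now let $j\in\mathcal J$. We may take $x_j=0$. The functions $h$, $\pt_xh$ and $(G(s)-h)/t$ vanish at $0$ to order at least $2k+1$. By \eqref{eq:qeps} and Lemmas \ref{lem:tame} and \ref{lem:uniform}, they are $O(1)$ in $H^{2k-1}$ and $O(\eps^{-3/2})$ in $H^{2k+1}$. In \eqref{eq:zero}, replace $G(s)$ by $h$, then $\eu^{-is}$ by $1$, and then $x-2s$ by $0$. Each error is $O(t)$ times a value of $\eu^{-itD^2}\phi$ at a point $O(t)$, where $\phi$ is one of these three functions. We estimate it by \eqref{eq:taylor} with $(\kappa,r)=(k-\frac78,2k-1)$ and with $(\kappa,r)=(k,2k+1)$. The result is
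\be\label{eq:upper}
\big|(\eu^{-itD^2}h)|_{x=0}\big|\lesssim\min\big(|t|^{k+1/8},\,|t|^{k+1}\eps^{-3/2}\big).
\ee

Write $h=a_\eps\varphi_\eps+\phi_\eps$, with $a_\eps$ chosen so that $\phi_\eps$ vanishes to order $2k+3$ at $0$. Then $a_\eps$ has a nonzero limit. Near $0$, the function $\phi_\eps/\chi_\eps$ is bounded in $C^\infty$ and vanishes to order $2k+1$. Near the other points $x_l$ with $l\in\mathcal J$, the same is true of $h/\chi_\eps(\bar\zeta_lz)$. By \eqref{eq:pointwise}, $\phi_\eps$ is therefore $O(1)$ in $H^{2k+1}$ and $O(\eps^{-3/2})$ in $H^{2k+3}$. Using \eqref{eq:taylor} with $\kappa=k+\frac18$ and with $\kappa=k+1$, we see that \eqref{eq:upper} holds for $\phi_\eps$. Hence it holds for $\varphi_\eps$. Lemma \ref{lem:transition} now gives
$$
\min(1,|t|\eps^{-2})\lesssim\min(|t|^{1/8},|t|\eps^{-3/2}).
$$
This says that $1\lesssim|t|^{1/8}$ if $|t|\geq\eps^2$, and that $1\lesssim\eps^{1/2}$ otherwise. Both are false in the limit, which proves the claim.

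\step3 Start from a polynomial $q_k\in\mathcal Q_k$ with $k$ the smallest admissible integer. By \eqref{eq:rate}, it has no singular time in some interval $[-\delta,0)$. By Steps 1 and 2, we can choose $q_{k+1},q_{k+2},\dots$ successively, with $q_l\in\mathcal Q_l$, with no singular time in the same interval $[-\delta,0)$, and with $\|q_{l+1}-q_l\|_{H^{2l+1}}$ as small as we please.

By Lemma \ref{lem:uniform}(i), there are $\delta_l>0$ such that fields within $\delta_l$ of $q_l$ in $H^3$ have no singular time in $[-\delta,-\delta/l]$. Choose the increments so small that $q_l$ converges in $H^\infty_+$ to some $q_\infty$, that $\|q_\infty-q_l\|_{H^3}<\delta_l$ for all $l$, and that $\pt_x^{2\nu_j-1}q_\infty(x_j)\neq0$ for $j\notin\mathcal J$.

The state $X$ with field $q_\infty$ then has no singular time in $[-\delta,0)$. So $u_0=\Phi_{-\delta}(X)$ is a smooth datum of mass $\mathfrak M$, and its solution blows up at time $\delta$ with terminal state $X$. The field $q_\infty$ is flat at $x_j$ for $j\in\mathcal J$. By Theorem \ref{thm:inverse}(i), the rates are the prescribed ones. \qed

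\section{Global existence for generic data}

We prove Theorem \ref{thm:generic}. By Lemma \ref{lem:uniform}(i), the data with no singular time in $[-n,n]$ form an open set. So the set of global data is a $G_\delta$, and it remains to prove density.

\step1 Fix $d\geq1$. Call a pair $(\mu,Q)\in\R\times\C^d$ \emph{bad} if it is associated by \eqref{eq:type} with some $u_0$ of type $d$ that has a singular time. We claim that the bad pairs form a Lebesgue null set.

By Lemma \ref{lem:type} and Proposition \ref{prop:flow}, such a $u_0$ equals $\Phi_t(X)$, where $X$ has $M\geq1$ particles and a nonzero field $q=P_1/Q_1$ of type $d-M$. By \eqref{eq:Qq}, the pair $(\mu,Q)$ is a polynomial function of the numbers
$$
\widehat{|u_0|^2}(n)=\la A_t^n\ub,\ub\ra,\qquad0\leq n\leq d,
$$
where $A_t$ and $\ub$ belong to $X$. These numbers are locally Lipschitz functions of $t$ and of the parameters $(P_1,Q_1,x_j,v_j)$, because $V$ is locally Lipschitz in operator norm. They do not change if $q$ is multiplied by $\eu^{i\vartheta}$, as one sees by conjugating with $\eu^{i\vartheta}\oplus1$. So we may assume that the lowest nonzero coefficient of $P_1$ is positive.

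The admissible parameters form a semialgebraic set. Since $q$ has a zero on $\T$, the polynomial $Q_1$ determines the constant in \eqref{eq:type}, and hence it determines $|P_1|$ on $\T$. This leaves finitely many choices for $P_1$ and for the $x_j$. So the parameter set has dimension at most $2(d-M)+M\leq2d-1$. Together with $t$, we have at most $2d$ dimensions, and a locally Lipschitz image of such a set is null in $\R^{2d+1}$.

\step2 It suffices to approximate a polynomial $p$ with $p(0)\neq0$ and no zeros on $\T$. Write $p=BO$, where $B$ is a finite Blaschke product and $O$ is a polynomial without zeros in $\ov\D$, with $O(0)>0$. By Step 1, we can perturb $\|p\|_{L^2}^2$ and the Taylor polynomials of the entire function $Q_p$ to obtain pairs $(\mu_d,Q_d)$ that are not bad, such that $\mu_d\to\|p\|_{L^2}^2$ and $Q_d\to Q_p$ locally uniformly in $\C$.

Let $\varrho_d$ be the rational function that equals $\mu_d-2\re(zQ_d'/Q_d)$ on $\T$. Then $\varrho_d(z)\to O(z)\ov{O(1/\bar z)}$ locally uniformly in $\C\setminus\{0\}$. In particular $\varrho_d>0$ on $\T$ for large $d$. Let $O_d=P_d/Q_d$ be the outer function with $|O_d|^2=\varrho_d$ and $O_d(0)>0$, given by the Fej\'er--Riesz theorem. Since $\log\varrho_d\to\log|O|^2$ in $C^\infty(\T)$, we have $O_d\to O$ in $H^\infty_+$. The identity $O_d(z)=\varrho_d(z)/\ov{O_d(1/\bar z)}$ then gives locally uniform convergence in $|z|>1$.

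The poles of $B$ are zeros of $O$. By Hurwitz's theorem, there are Blaschke products $B_d\to B$, of the same degree as $B$, whose poles are zeros of $P_d$, counted with multiplicity. Thus $B_dO_d$ has type $d$, with the pair $(\mu_d,Q_d)$. It therefore has no singular time, and its solution is global. Since $B_dO_d\to p$ in $H^\infty_+$, the proof is complete. \qed

\end{document}
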